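# The Widom formula and entanglement entropy for periodic Schrödinger operators in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the logarithmically enhanced area law, with its exact coefficient, for periodic Schrödinger operators in dimension $d\ge2$. The result holds at every Fermi energy, with no assumption on band crossings or on the regularity of the Fermi surface. When the coefficient vanishes, the entropy is $O(L^{d-1})$. For translation-invariant systems, we prove the entropy formula when the region and the Fermi sea are arbitrary bounded sets of finite perimeter. In that generality the formula holds for Rényi indices above $1-1/d$ and fails below this value.

## 1. Introduction

Let $\Pi$ be the Fermi projection of a one-particle Hamiltonian on $L^2(\mathbb R^d)$. For a bounded set $\Lambda$ of positive measure, put
$$T_L(f)=\operatorname{Tr}f(1_{L\Lambda}\Pi 1_{L\Lambda}),\qquad 
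I(f)=\int_0^1\frac{f(s)-(1-s)f(0)-sf(1)}{s(1-s)}\,ds .$$
Let $\mathcal F_\gamma$ be the class of continuous functions on $[0,1]$ with $|f(s)|\le C(s(1-s))^\gamma$.

The Rényi entanglement entropy of the free-fermion ground state is $T_L(h_\alpha)$, where
$$h_\alpha(s)=\frac{\log(s^\alpha+(1-s)^\alpha)}{1-\alpha}.$$
The limit $h_1$ gives the von Neumann entropy. One has $h_\alpha\in\mathcal F_\gamma$ for $\gamma<\min(\alpha,1)$, and $I(h_\alpha)=\frac{\pi^2}{6}(1+\frac1\alpha)$.

### Previous results

**Translation-invariant systems.** For $\Pi=1_\Gamma(D)$, where $D=-i\nabla$, Gioev and Klich [GK] predicted the $L^{d-1}\log L$ asymptotics of the entropy from a conjecture of Widom. Sobolev [So] and Leschke, Sobolev and Spitzer [LSS] proved these formulas for piecewise smooth $\Lambda$ and $\Gamma$. Bollmann and Müller [BM] treated piecewise smooth matrix symbols.

**Rough sets.** Fournais, Dam Larsen, Seiringer and Solovej [FLSS] proved Widom's formula for polynomial $f$ and sets of finite perimeter. I know this work only through the account in [KL]. Kulikov and Dam Larsen [KL] reached the entropy when one boundary has finite upper Minkowski content and the other set is a finite union of parallelepipeds. Azimifard [Az] extended their eigenvalue bound to two boundaries of finite upper Minkowski content. This condition is strictly stronger than finite perimeter.

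**Schrödinger operators.** Müller and Schulte [MS] treated compactly supported potentials, and Ma and Zheng [MZ] treated smooth semiclassical traps. For periodic potentials, the basic model of electrons in a crystal, Pfirsch and Sobolev [PS] proved the enhanced area law for smooth potentials **in dimension one**. Pfeiffer and Spitzer [PfS], discussing that result, record that "the higher dimensional case remains an open problem."

We solve this problem. Throughout, $d\ge2$.

### New results

Let
$$H=(D-A)\cdot\mathsf g(D-A)+V,\qquad \Pi=1_{(-\infty,\mu]}(H).$$
Here $\mathsf g$ is a constant real positive definite matrix. The potentials $A\in C^1$ and $V\in L^{s_0}_{\rm loc}$ are real and $\mathbb Z^d$-periodic, with $s_0\ge2$ and $s_0>d/2$. A linear change of variables reduces any period lattice to this form. Coulomb singularities in $d=3$ are allowed.

Let $\Pi(k)$, $k\in\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$, be the Bloch fibres of $\Pi$. We define the *Fermi surface* $F_\mu$ as the jump set of $\Pi(\cdot)$. That is, $k\in F_\mu$ if there are a unit vector $n(k)$ and distinct operators $\Pi^\pm(k)$ such that
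$$\Pi(k+\varepsilon\xi)\to\Pi^\pm(k)\quad\text{on }\{\pm\,\xi\cdot n(k)>0\}$$
in $L^1_{\rm loc}(d\xi)$ as $\varepsilon\downarrow0$. The *multiplicity* is $m(k)=\operatorname{rank}(\Pi^+(k)-\Pi^-(k))$. Where exactly one band function equals $\mu$ and has nonzero gradient, $F_\mu$ is its level surface and $m=1$.

Write $\partial^*\Lambda$ for the reduced boundary, $\nu$ for its outer normal, and $\sigma$ for $(d-1)$-dimensional Hausdorff measure. Set
$$\mathcal J=\frac1{(2\pi)^{d+1}}\int_{\partial^*\Lambda}\int_{F_\mu}m(k)\,|\nu(x)\cdot n(k)|\,d\sigma(k)\,d\sigma(x).$$

**Theorem 1.** Let $\mu\in\mathbb R$ and $f\in\mathcal F_\gamma$. Assume one of the following:

- $\Lambda$ is a bounded Lipschitz domain and $\gamma>0$;
- $\Lambda$ is a bounded set of finite perimeter and $\gamma>1-1/d$.

Then $\mathcal J<\infty$ and
$$T_L(f)=I(f)\,\mathcal J\,L^{d-1}\log L+o(L^{d-1}\log L).\tag{1}$$
Moreover, $\mathcal J>0$ if and only if $\sigma(F_\mu)>0$. This holds whenever $\mu$ is interior to the range of a band function. If $\sigma(F_\mu)=0$, then $T_L(f)=O(L^{d-1})$.

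The last assertion covers semimetals with conical points or nodal lines, as well as insulators. In particular, no periodic Schrödinger operator of this class has entropy growth strictly between $L^{d-1}$ and $L^{d-1}\log L$.

**Theorem 2.** Let $\Lambda,\Gamma$ be bounded sets of finite perimeter and let $\Pi=1_\Gamma(D)$. Define $\mathcal J$ using $\partial^*\Gamma$ and $m=1$.

1. Formula (1) holds for $f\in\mathcal F_\gamma$ with $\gamma>1-1/d$. In particular, it holds for the von Neumann entropy.
2. For $f\in\mathcal F_{1-1/d}$, one has $T_L(f)=O(L^{d-1}\log L)$.
3. There is such a pair, with $\Gamma$ a cube, for which $\limsup_{L\to\infty}T_L(h_\alpha)/(L^{d-1}\log L)=\infty$ for every $0<\alpha<1-1/d$.

### Method

Kobayashi, Sugimoto and Tomita [KST], extending an argument of Gröchenig, split a symbol into pieces of different scales. They write each piece as an integral of phase-space translates of a rank-one operator dilated to that scale. This gives trace-norm bounds for operators and commutators.

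We apply that representation to the derivative of a smoothed Fermi projection with respect to the smoothing scale, and use it to evaluate the trace. Each rank-one term sees only a blow-up of the region and a blow-up of the symbol. Bounded variation is enough to identify these blow-ups. Bloch projections have bounded variation at every energy, even where they are not piecewise smooth.

## 2. Preliminaries

### Schatten classes

For $0<q\le1$, the quantity $\|\cdot\|_q^q$ is subadditive [BS, Ch. 11]. Applying this to $TT^*$ and $T^*T$ gives
$$\|T\|_q^q\le\sum_i\|Te_i\|_q^q,\qquad \|T\|_q^q\le\sum_i\|e_iT\|_q^q\qquad(0<q\le2)\tag{2}$$
whenever the $e_i$ are orthogonal projections with sum $1$.

### Bounded variation

We use the following facts from [AFP, Ch. 3].

**(B1)** If $B$ is a ball or a box of fixed shape, then
$$\min(|B\cap\Lambda|,|B\setminus\Lambda|)^{1-1/d}\le C\operatorname{Per}(\Lambda;B).$$
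Also $BV(B)\subset L^{d/(d-1)}(B)$.

**(B2)** For $x\in\partial^*\Lambda$, the functions $1_\Lambda(x+\varepsilon\,\cdot)$ converge in $L^1_{\rm loc}$ to $1_{\{y\cdot\nu(x)<0\}}$. Their perimeter measures converge vaguely to $\sigma$ restricted to $\nu(x)^\perp$.

**(B3)** Let $p\in BV$ have jump set $J_p$, normal $n$ and traces $p^\pm$. For $|\nabla p|$-almost every $k\notin J_p$, the functions $p(k+\varepsilon\,\cdot)$ converge in $L^1_{\rm loc}$ to a constant. On $J_p$ one has $\nabla p=(p^+-p^-)\,n\,d\sigma$.

**(B4)** On almost every line in a fixed direction, the jumps of the restriction of $p$ are the points of $J_p$ on that line, and its one-sided limits there are $p^\pm$ [AFP, Theorem 3.108].

### Discretization

For finite $E\subset\mathbb Z^d$, let $|\partial E|$ be the number of nearest-neighbour edges leaving $E$. Applying (B1) to unions of unit cells gives its lattice version.

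Let $\mathcal C=[0,1)^d$. For a bounded set $\Lambda$ of finite perimeter, define
$$E_L=\{z\in\mathbb Z^d:|L\Lambda\cap(z+\mathcal C)|>\tfrac12\},\qquad
v_z=\int_{z+\mathcal C}|1_{L\Lambda}(x)-1_{E_L}(z)|\,dx .$$
Apply (B1) to single cells and to pairs of adjacent cells. This gives
$$|\partial E_L|+\sum_zv_z^{q/2}\le CL^{d-1}\qquad(q\ge2-2/d).\tag{3}$$
If $\Lambda$ is Lipschitz, only $O(L^{d-1})$ of the $v_z$ are nonzero, so (3) holds for every $q>0$.

### Smoothing

For a bounded $N\times N$ matrix function $p$ on $\mathbb T^d$, let $P=p(D)$ be the operator on $\ell^2(\mathbb Z^d;\mathbb C^N)$ with matrix $\check p(z-z')$, where
$$\check p(z)=(2\pi)^{-d}\int_{\mathbb T^d}e^{ik\cdot z}p(k)\,dk.$$

Fix real radial functions $a\in C_c^\infty(B_{2/3})$ and $b\in C_c^\infty(B_{1/4})$, with $a=1$ on $B_{1/2}$ and $\int b=1$. Then $\kappa=a*b$ equals $1$ for $|y|\le1/4$ and vanishes for $|y|\ge1$. The Schwartz function $\rho=(2\pi)^{-d}\hat\kappa$ has integral $1$, and its moments of positive order vanish. For $t\ge1$, put
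$$p_t(k)=\int\rho(\xi)p(k-\xi/t)\,d\xi,\qquad P_t=p_t(D).$$
Then $\check p_t(z)=\kappa(z/t)\check p(z)$. In particular, $P_1$ commutes with every $1_E$. If $p\in BV$, then
$$\|p_t\|_\infty+\|\nabla p_t\|_{L^1}\le C,\qquad \|p-p_t\|_{L^1}\le C/t.\tag{4}$$

## 3. The Widom formula for matrix symbols of bounded variation

**Theorem 3.** Let $p\in BV\cap L^\infty(\mathbb T^d;\mathbb C^{N\times N})$, and let $\Lambda$ be bounded with finite perimeter. For a polynomial $f$ with $f(0)=0$, put
$$f_k(s)=\operatorname{tr}f\big((1-s)p^-(k)+sp^+(k)\big),\qquad k\in J_p.$$
Then
$$\begin{aligned}\operatorname{Tr}f(1_{E_L}P1_{E_L})={}&\frac{L^d|\Lambda|}{(2\pi)^d}\int_{\mathbb T^d}\operatorname{tr}f(p)\,dk\\
&+\frac{L^{d-1}\log L}{(2\pi)^{d+1}}\int_{\partial^*\Lambda}\int_{J_p}I(f_k)\,|\nu\cdot n|\,d\sigma\,d\sigma+o(L^{d-1}\log L).\end{aligned}$$

**Proof.** By linearity, take $f(s)=s^r$. The case $r=1$ follows from (3), so let $r\ge2$.

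*Step 1: introduce the scale.* For $\omega\in\mathcal C$, set $\chi_\omega(z)=1_{L\Lambda}(z+\omega)$. Define
$$\Phi_L(t)=\int_{\mathcal C}\operatorname{Tr}\big[(\chi_\omega P_t\chi_\omega)^r-\chi_\omega P_t^r\big]\,d\omega .$$
Then $\Phi_L(1)=0$. At $t=cL$, with $c=4\operatorname{diam}\Lambda$, we have $\chi_\omega P_t\chi_\omega=\chi_\omega P\chi_\omega$. Also
$$\int_{\mathcal C}\|\chi_\omega-1_{E_L}\|_1\,d\omega=N\sum_zv_z=O(L^{d-1}).$$
Together with (4), this gives
$$\operatorname{Tr}(1_{E_L}P1_{E_L})^r-\frac{L^d|\Lambda|}{(2\pi)^d}\int\operatorname{tr}p^r\,dk=\int_1^{cL}t\Phi_L'(t)\,\frac{dt}t+O(L^{d-1}).\tag{5}$$
We will show that $L^{1-d}t\Phi_L'(t)$ is uniformly bounded and has a limit as $t\to\infty$ and $t/L\to0$. By (5), that limit is the coefficient of $L^{d-1}\log L$.

For an operator $S$ and a projection $\eta$, write
$$G_r(S,\eta)=r\,\eta(S\eta)^{r-1}-\sum_{i=0}^{r-1}S^i\eta S^{r-1-i}.$$
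This vanishes if $S$ and $\eta$ commute. By cyclicity of the trace,
$$\Phi_L'(t)=\int_{\mathcal C}\operatorname{Tr}\big[(\partial_tP_t)\,G_r(P_t,\chi_\omega)\big]\,d\omega.\tag{6}$$
All matrix sums here are finite.

*Step 2: the rank-one representation.* Write $\partial_lp=\tau_l\,|\nabla p|$, with $\tau_l$ bounded, and put $a_l=D_la$. Define unitary operators on $L^2(\mathbb R^d)$ by
$$(\mathcal U_{x,k,t}u)(y)=t^{-d/2}e^{ik\cdot y}u((y-x)/t).$$
Integration by parts gives $z_l\check p(z)=i(2\pi)^{-d}\int e^{ik\cdot z}\tau_l\,d|\nabla p|$. Therefore
$$t\partial_t\check p_t(z)=\frac1{(2\pi)^dt}\sum_l(D_l\kappa)(z/t)\int e^{ik\cdot z}\tau_l(k)\,d|\nabla p|(k).$$
Since $D_l\kappa=a_l*b$ and $b$ is even, for every $\omega$ we obtain
$$t\partial_t\check p_t(z-z')=\frac1{(2\pi)^dt}\sum_l\iint\tau_l(k)\,(\mathcal U_{x,k,t}a_l)(z+\omega)\,\overline{(\mathcal U_{x,k,t}b)(z'+\omega)}\,dx\,d|\nabla p|(k).\tag{7}$$

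Insert (7) into (6). Summation over the lattice and integration over $\omega$ produce an inner product in $L^2(\mathbb R^d)$. There $P_t$ acts as the Fourier multiplier with periodic symbol $p_t$. Conjugation by $\mathcal U_{x,k,t}$ turns this multiplier into
$$S_{k,t}=p_t(k+D/t),$$
and turns $1_{L\Lambda}$ into $1_{L\Lambda}(x+t\,\cdot)$. Define
$$g_k(S,\eta)=\sum_l\operatorname{tr}\big[\tau_l(k)\langle b,G_r(S,\eta)a_l\rangle\big],$$
where the inner product is taken entrywise and is an $N\times N$ matrix. Put $\varepsilon=t/L$ and replace $x$ by $Lx$. We get the exact identity
$$L^{1-d}t\Phi_L'(t)=\frac1{(2\pi)^d\varepsilon}\iint g_k\big(S_{k,t},1_\Lambda(x+\varepsilon\,\cdot)\big)\,dx\,d|\nabla p|(k).\tag{8}$$

*Step 3: domination.* Let $R=r+1$. We claim that every indicator function $\eta$ satisfies
$$|g_k(S_{k,t},\eta)|\le C\operatorname{Per}(\{\eta=1\};B_R).\tag{9}$$
The convolution kernel of $S=S_{k,t}$ is supported in the unit ball. So the left side depends only on the restriction of $\eta$ to $B_R$.

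Let $F$ be the smaller of $B_R\cap\{\eta=1\}$ and $B_R\cap\{\eta=0\}$. We may replace $\eta$ by $1_F$ or $1-1_F$, respectively. Since $G_r(S,0)=G_r(S,1)=0$, the operator $G_r(S,\eta)$ is then a fixed linear combination of words in $S$ and $1_F$ that contain $1_F$.

Each such word has the form $S^i1_FY1_FS^j$ with $\|Y\|\le C$. The symbol of $S$ is uniformly bounded, and $\hat a_l,\hat b\in L^1$. Hence $S^ja_l$ and $(S^*)^ib$ are uniformly bounded functions. Each word therefore contributes at most $C|F|$, and (B1) proves (9).

For $\eta=1_\Lambda(x+\varepsilon\,\cdot)$, the perimeter in (9) equals
$$w_\varepsilon(x)=\varepsilon^{1-d}\sigma\big(\partial^*\Lambda\cap B(x,R\varepsilon)\big).$$
Multiply and divide the integrand in (8) by $w_\varepsilon(x)$, with $0/0=0$. Fubini's theorem and the substitution $x=x_0+\varepsilon u$ give
$$L^{1-d}t\Phi_L'(t)=\frac1{(2\pi)^d}\int\!\!\int_{\partial^*\Lambda}\!\int_{B_R}\frac{g_k\big(S_{k,t},1_\Lambda(x_0+\varepsilon(u+\cdot))\big)}{w_\varepsilon(x_0+\varepsilon u)}\,du\,d\sigma(x_0)\,d|\nabla p|(k).\tag{10}$$
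The integrand is uniformly bounded by (9), and the measure is finite and independent of $t$ and $L$. This proves the required uniform bound.

*Step 4: blow up.* Let $t\to\infty$ and $\varepsilon\to0$. By (B3), for $|\nabla p|$-almost every $k$ the symbols of $S_{k,t}$ converge pointwise and boundedly. Thus $S_{k,t}$ converges strongly.

Off $J_p$, the limit is a constant matrix, for which $G_r=0$. On $J_p$, the limit is
$$S_k=p^-+\Delta\,\theta(n\cdot D),\qquad \Delta=p^+-p^-,\qquad \theta(s)=\int_{\xi_1<s}\rho(\xi)\,d\xi.$$

By (B2), multiplication by the indicator in (10) converges strongly to multiplication by $1_{\{(y+u)\cdot\nu<0\}}$. The denominator converges to $\sigma(B(u,R)\cap\nu^\perp)>0$. This number is also the area of the slice of $B_R$ through $u$ perpendicular to $\nu$, so it cancels when we integrate over that slice. By dominated convergence, (10) tends to
$$\frac1{(2\pi)^d}\int_{J_p}\int_{\partial^*\Lambda}\int_{-R}^Rg_k(S_k,1_{\{y\cdot\nu<s\}})\,ds\,d\sigma\,d|\nabla p|.\tag{11}$$

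*Step 5: reduce to scalars.* Write $f_k(s)=\sum_jc_j(k)s^j$ and $X_s=p^-+s\Delta$. Cyclicity of the matrix trace gives
$$r\operatorname{tr}(\Delta X_s^{r-1})=f_k'(s),\qquad 
\sum_{i=0}^{r-1}\operatorname{tr}(\Delta X_s^iX_{s'}^{r-1-i})=\frac{f_k(s)-f_k(s')}{s-s'}.$$
The scalar operators $\Theta=\theta(n\cdot D)$ and $\eta$ commute with constant matrices. Comparing coefficients in these two identities therefore gives
$$\operatorname{tr}_{\mathbb C^N}\big[\Delta\,G_r(p^-+\Delta\Theta,\eta)\big]=\sum_{j=2}^rc_j(k)G_j(\Theta,\eta).$$
By (B3), expression (11) equals $(2\pi)^{-d}\iint\sum_{j\ge2}c_j(k)K_j(n,\nu)\,d\sigma\,d\sigma$, where
$$K_j(n,\nu)=\int_{\mathbb R}\big\langle b,\,G_j(\theta(n\cdot D),1_{\{y\cdot\nu<s\}})\,(n\cdot D)a\big\rangle\,ds .$$
The kernel of $\Theta$ is supported in the unit ball, so this integrand vanishes for $|s|\ge R$.

All operators in $K_j$ act separately on the lines $y=y'+vn$, $y'\perp n$. If $n\cdot\nu=0$, the indicator is constant on each line and $K_j=0$. Otherwise, substitute $s=y'\cdot\nu+s'(n\cdot\nu)$ on each line. Since $a$ and $b$ are radial, this yields
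$$K_j(n,\nu)=|n\cdot\nu|\,K_j(e_1,\pm e_1),\qquad \pm=\operatorname{sgn}(n\cdot\nu).$$
Because $\int_{\partial^*\Lambda}n\cdot\nu\,d\sigma=0$, the two signs have equal weight. Put $\iota_j=\frac12\big(K_j(e_1,e_1)+K_j(e_1,-e_1)\big)$. The coefficient of $L^{d-1}\log L$ in (5) is then
$$\frac1{(2\pi)^d}\int_{\partial^*\Lambda}\int_{J_p}\sum_{j\ge2}c_j(k)\,\iota_j\,|n\cdot\nu|\,d\sigma\,d\sigma.\tag{12}$$
The constants $\iota_j$ do not depend on $p$, $N$, $\Lambda$ or $r$.

*Step 6: identify the constants.* Take $N=1$, $p=1_{\{|k_1|<\pi/2\}}$, $\Lambda=\mathcal C$, $f=s^j$, and integer $L$. Orient $n$ so that $p^-=0$. Then (12) equals $2\iota_j/\pi$.

In this example the trace equals $L^{d-1}\operatorname{Tr}M_L^j$, where $M_L$ is the $L\times L$ Toeplitz matrix with symbol $1_{(-\pi/2,\pi/2)}$. The classical one-dimensional formula ([Ba], the Toeplitz form of [LW]) states that
$$\operatorname{Tr}M_L^j=L/2+\pi^{-2}I(s^j)\log L+o(\log L).$$
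Hence $\iota_j=I(s^j)/(2\pi)$. Since $I(1)=I(s)=0$, substitution in (12) completes the proof. ∎

## 4. Commutator estimates

In this section $p$ is projection-valued. For an integer $t\ge1$, partition $\mathbb T^d$ into $t^d$ equal cubes $\Omega$, and put
$$\beta_q(t)=t^{1-d}\sum_\Omega\Big(\frac1{|\Omega|}\int_\Omega|p-p_t|^2\Big)^{q/2}.$$
We begin with an estimate of Birman–Solomyak type.

**Lemma 4.** If $0<q\le2$ and $F\subset\mathbb Z^d$ lies in a cube of side $6t$, then
$$\|1_F(P-P_t)\|_q^q=\|(P-P_t)1_F\|_q^q\le C(|F|/t^d)^{q/2}\,t^{d-1}\beta_q(t).$$

**Proof.** The equality follows by taking adjoints. By the Fourier transform and (2), it suffices to estimate the operators with kernels
$$1_F(z)\,e^{ik\cdot z}\,(p-p_t)(k)\,1_\Omega(k).$$
Fix $z_0\in F$ and $k_0\in\Omega$. Up to unitary factors, we may replace the exponential by $e^{i(k-k_0)\cdot(z-z_0)}$. Expand this in its power series.

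Since $|k-k_0|\le C/t$ and $|z-z_0|\le Ct$, the term with multi-index $\alpha$ has rank at most $N$ and norm at most
$$\frac{C^{|\alpha|}}{\alpha!}\,|F|^{1/2}\|p-p_t\|_{L^2(\Omega)}.$$
Sum over $\alpha$, using subadditivity for $q\le1$ and the triangle inequality for $q>1$. Then sum the $q$th powers over $\Omega$. ∎

**Proposition 5.** Let $E\subset\mathbb Z^d$ be finite and nonempty. Let $j_0$ be the least integer with $2^{j_0d}\ge2|E|$.

(a) For $0<q\le1$,
$$\|[1_E,P]\|_q^q\le C|\partial E|\sum_{j=0}^{j_0}\beta_q(2^j).$$

(b) If $p\in BV$ and $q=2-2/d$, then
$$\|[1_E,P]\|_q^q\le C|\partial E|\log(2+|E|).$$

The constants do not depend on $E$.

**Proof.** Write $R_j=P-P_{2^j}$ and $\Delta_j=R_j-R_{j+1}$. The matrix of $\Delta_j$ is supported in $2^{j-2}\le|z-z'|<2^{j+1}$. Also $[1_E,P]=[1_E,R_0]$.

(a) Let $\chi_j$ be the indicator of the union of the dyadic cubes of side $2^j$ in which $E$ has density greater than $1/2$. Then $\chi_0=1_E$ and $\chi_{j_0}=0$. Telescoping $[\chi_j,R_j]$ gives
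$$[1_E,P]=\sum_{j<j_0}\Big([\chi_j-\chi_{j+1},R_j]+[\chi_{j+1},\Delta_j]\Big).\tag{13}$$

Call a dyadic cube $Q$ of side $2^{j+1}$ *mixed* if $E$ and its complement each contain at least $2^{jd}/2$ points of $3Q$. By the lattice version of (B1), there are at most $C|\partial E|\,2^{-j(d-1)}$ mixed cubes.

If $Q$ is not mixed, then $\chi_j=\chi_{j+1}$ on $Q$, and $\chi_{j+1}$ is constant on $3Q$. The latter implies $1_Q[\chi_{j+1},\Delta_j]=0$.

Thus the $j$th term of (13) is a sum over mixed cubes. Each cube contributes boundedly many operators of the form $1_QR_i$ or $R_i1_Q$, with $i\in\{j,j+1\}$, multiplied by contractions. By Lemma 4, its contribution to $\|\cdot\|_q^q$ is at most
$$C2^{j(d-1)}\big(\beta_q(2^j)+\beta_q(2^{j+1})\big).$$
Summing proves (a).

(b) Put $u=p-p_t$. Since $u$ is uniformly bounded and $2/q=d/(d-1)\le2$, the Sobolev inequality gives
$$\Big(\frac1{|\Omega|}\int_\Omega|u|^2\Big)^{q/2}\le C\Big(\frac1{|\Omega|}\int_\Omega|u|^{2/q}\Big)^{q/2}\le Ct^{d-1}|\nabla u|(\Omega)+Ct^d\|u\|_{L^1(\Omega)}.$$
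By (4), $\sup_t\beta_q(t)<\infty$. Lemma 4 now reads $\|1_F(P-P_t)\|_q^q\le C|F|^{1-1/d}$.

Let $T_j=[1_E,\Delta_j]$. For a dyadic cube $Q$ of side $2^{j+1}$, let $F_Q$ be the smaller of $3Q\cap E$ and $3Q\setminus E$. Then $1_QT_j=\pm1_Q[1_{F_Q},\Delta_j]$. By (2) and (B1),
$$\|T_j\|_q^q\le C\sum_Q|F_Q|^{1-1/d}\le C|\partial E|.$$
In each dyadic cube of side $2^{j_0}$, the set $E$ has density at most $1/2$. The same estimates therefore give $\|1_ER_{j_0}\|_q^q\le C|\partial E|$.

It remains to sum the $T_j$. Choose $\psi\in C_c^\infty(\mathbb R^d\setminus\{0\})$ equal to $1$ on $\{1/4\le|y|\le2\}$. Let $\Psi_j$ multiply matrix entries by $\psi(2^{-j}(z-z'))$, so that $\Psi_jT_j=T_j$.

By Fourier inversion, $\Psi_j$ is an integral of unitary conjugations against a measure of mass at most $\|\hat\psi\|_{L^1}$. So the map $(X_j)\mapsto\sum_j\Psi_jX_j$ is bounded from $\ell^1(\mathfrak S_1)$ to $\mathfrak S_1$. The multipliers have boundedly overlapping supports, so it is also bounded from $\ell^2(\mathfrak S_2)$ to $\mathfrak S_2$. Since $1\le q<2$, complex interpolation gives
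$$\Big\|\sum_{j<j_0}T_j\Big\|_q^q\le C\sum_{j<j_0}\|T_j\|_q^q\le Cj_0|\partial E|.$$
The identity $[1_E,P]=\sum_{j<j_0}T_j+[1_E,R_{j_0}]$ now proves (b). ∎

## 5. From the lattice to the continuum

A *lattice model* for an orthogonal projection $\Pi$ on $L^2(\mathbb R^d)$ is an operator
$$W:\ell^2(\mathbb Z^d;\mathbb C^N)\to L^2(\mathbb R^d),\qquad Wc=\sum_zw(\cdot-z)c_z,$$
where $w$ is a row vector with $|w(x)|\le C_K(1+|x|)^{-K}$ for every $K$, such that
$$WW^*\Pi=\Pi,\qquad W^*\Pi W=P=p(D).\tag{14}$$
These identities imply that $P$ is a projection.

**Lemma 6.** Suppose that $\Pi$ has a lattice model and $\Lambda$ is bounded with finite perimeter. Put $X=1_{L\Lambda}\Pi1_{L\Lambda}$ and $E=E_L$. Then, for integers $r\ge1$,
$$\operatorname{Tr}X^r=\operatorname{Tr}(1_EP1_E)^r+O(L^{d-1}).\tag{15}$$
For each $q\in(0,2]$ for which (3) holds,
$$\operatorname{Tr}(X-X^2)^{q/2}\le C\|[1_E,P]\|_q^q+CL^{d-1}.\tag{16}$$

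**Proof.** Let $\chi=1_{L\Lambda}$ and $\tilde\chi=1_{E+\mathcal C}$. Write
$$Z=\chi W-W1_E=Z_1+Z_2,\qquad Z_1=(\chi-\tilde\chi)W,\qquad Z_2=\tilde\chi W-W1_E.$$
Split these operators into blocks from a site $z$ to a cell $z'+\mathcal C$. Every block has rank at most $N$. For $Z_1$ and $Z_2$, respectively, its norm is at most
$$C_K(1+|z-z'|)^{-K}v_{z'}^{1/2}\qquad\text{and}\qquad C_K(1+|z-z'|)^{-K}|1_E(z)-1_E(z')|.$$
Since $\sum_z|1_E(z+y)-1_E(z)|\le C|y||\partial E|$, inequality (2) gives
$$\|Z_1\|_q^q\le C\sum_zv_z^{q/2},\qquad\|Z_2\|_q^q\le C|\partial E|\qquad(0<q\le2).\tag{17}$$

By (14), the operator $Y=\Pi W=WP$ satisfies $YY^*=\Pi$ and $Y^*W=P$. Hence $X$ and $Y^*\chi Y$ have the same nonzero eigenvalues. Moreover,
$$Y^*\chi Y-P1_EP=PZ_1^*(\chi-\tilde\chi)Z_1P+Y^*Z_2P.$$
The trace norm of the right side is at most $\|Z_1\|_2^2+\|Z_2\|_1=O(L^{d-1})$. This proves (15).

Finally, $\operatorname{Tr}(X-X^2)^{q/2}=\|(1-\Pi)\chi\Pi\|_q^q$, and
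$$(1-\Pi)\chi\Pi=W(1-P)[1_E,P]Y^*+(1-\Pi)ZY^*.$$
Now (17) and (3) prove (16). ∎

**Proposition 7.** Let $\Lambda$ be bounded with finite perimeter. Suppose that $\Pi$ has a lattice model with $p\in BV$, and that $p^+$ and $p^-$ commute $\sigma$-almost everywhere on $J_p$. Suppose also that, for some $q\in(0,2]$,
$$\operatorname{Tr}(X-X^2)^{q/2}=O(L^{d-1}\log L).\tag{18}$$
Then (1) holds for every $f\in\mathcal F_\gamma$ with $\gamma>q/2$, where $\mathcal J<\infty$ is defined using $J_p$ and $m=\operatorname{rank}(p^+-p^-)$.

**Proof.** Distinct commuting projections are at distance $1$. Hence $\sigma(J_p)<\infty$ by (B3), and $\mathcal J<\infty$.

Let $f$ first be a polynomial with $f(0)=f(1)=0$. Diagonalizing $p^\pm$ simultaneously gives $f_k(s)=m_+f(s)+m_-f(1-s)$, with $m_++m_-=m(k)$. Thus $I(f_k)=m(k)I(f)$, and (1) follows from Theorem 3 and (15).

For general $f$ we use polynomial approximation, as in [LSS]. Given $\delta>0$, there is a polynomial $\tilde f$ vanishing at $0$ and $1$ with
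$$|f(s)-\tilde f(s)|\le\delta\,(s(1-s))^{q/2}.$$
To construct it, first cut off $f$ near the endpoints, using $\gamma>q/2$. Then divide by $s(1-s)$ and apply the Weierstrass theorem. By (18),
$$|T_L(f)-T_L(\tilde f)|\le C\delta L^{d-1}\log L.$$
Also $|I(f)-I(\tilde f)|\le C\delta$. Let $L\to\infty$ and then $\delta\to0$. ∎

## 6. Periodic operators: proof of Theorem 1

### 6.1. A lattice model

The Floquet transform $u\mapsto\sum_zu(x+z)e^{-ik\cdot z}$ decomposes $H$ into fibres $e^{ik\cdot x}\tilde H(k)e^{-ik\cdot x}$ on $L^2(\mathcal C)$. Here
$$\tilde H(k)=(D+k-A)\cdot\mathsf g(D+k-A)+V$$
has periodic boundary conditions. This is an analytic family with compact resolvent, locally uniformly bounded below [RS, §XIII.16].

Fix $k_0$ and choose $\lambda>\mu$ outside the spectrum of $\tilde H(k_0)$. The spectral projection below $\lambda$ has finite rank and is analytic near $k_0$. Gram–Schmidt gives a real-analytic orthonormal frame $\tilde U(k)$ for its range. Thus
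$$\tilde H(k)\tilde U(k)=\tilde U(k)M(k),$$
with $M(k)$ a real-analytic Hermitian matrix. Put $U(k)=e^{ik\cdot x}\tilde U(k)$. On a neighbourhood of the closure of a small open cube $O\ni k_0$, we have
$$\Pi(k)=U(k)\varpi(k)U(k)^*,\qquad \varpi(k)=1_{(-\infty,\mu]}(M(k)).\tag{19}$$

The columns of $U(k)$ are smooth in $k$ with values in $L^\infty(\mathcal C)$. To see this, put $H_0=D\cdot\mathsf gD+1$ and write
$$\tilde H(k)=H_0+\sum_lD_l\circ B_l(k)+V_k,$$
where $B_l(k)\in L^\infty$ and $V_k\in L^{s_0}$ depend polynomially on $k$. Then
$$\tilde U=H_0^{-1}(\tilde UM-V_k\tilde U)-\sum_lH_0^{-1}D_l(B_l\tilde U).$$
On the torus, $H_0^{-1}$ maps $L^r$ to $L^{r'}$ when $1/r-1/r'<2/d$. The operator $H_0^{-1}D_l$ does so when $1/r-1/r'<1/d$. Start with $r=2$. Since $s_0\ge2$ and $1/s_0<2/d$, each use of the equation lowers $1/r$ by a fixed amount and preserves smoothness in $k$. After finitely many steps we reach $L^\infty$.

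We glue these frames by a partition of unity, in the spirit of Kuchment's tight Wannier frames [Ku]. Cover $\mathbb T^d$ by finitely many such cubes $O_i$. Choose real $\phi_i\in C_c^\infty(O_i)$ with $\sum_i\phi_i^2=1$, and set
$$W(k)=(\phi_i(k)U_i(k))_i:\mathbb C^N\to L^2(\mathcal C).$$
Then $W(k)W(k)^*\Pi(k)=\Pi(k)$. The function
$$w(x+z)=(2\pi)^{-d}\int_{\mathbb T^d}e^{ik\cdot z}W(k)(x)\,dk,\qquad x\in\mathcal C,$$
is bounded and rapidly decreasing. It defines a lattice model, with
$$p(k)=W(k)^*\Pi(k)W(k),\qquad \Pi(k)=W(k)p(k)W(k)^*.\tag{20}$$
By (19) and (20), the functions $p$, $\Pi$ and, locally, $\varpi$ have the same jump set $F_\mu$. Their jumps have the same rank $m$.

### 6.2. Regularity at every Fermi energy

We use these standard properties of globally subanalytic sets and functions [DM].

- They are closed under Boolean operations, projection, composition and differentiation. They include semialgebraic functions and restrictions to a closed cube of functions analytic near that cube.
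- For each $K$, they admit finite $C^K$ cell decompositions compatible with any finite list of such sets and functions.
- In a globally subanalytic family of sets, the number of connected components is uniformly bounded. In a family of functions of one variable, so is the number of intervals of monotonicity.

We also use the theorem of Comte, Lion and Rolin [CLR]: the volume of the fibres of a bounded globally subanalytic family is a polynomial in globally subanalytic functions of the parameter and their logarithms. For one parameter $h\downarrow0$, Puiseux expansion then shows that the volume either vanishes for small $h$ or is asymptotic to
$$c\,h^\lambda|\log h|^j,\qquad c>0,\quad\lambda\in\mathbb Q,\quad j\in\{0,1,2,\dots\}.\tag{21}$$

**Proposition 8.** For every $\mu$, the symbol (20) has the following properties.

(a) $p\in BV$, and $p^+$ and $p^-$ commute $\sigma$-almost everywhere on $F_\mu$.

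(b) $\sup_t\beta_q(t)<\infty$ for every $q\in(0,1]$.

(c) If $\sigma(F_\mu)=0$, then $\sum_{j\ge0}\beta_q(2^j)<\infty$ for every $q\in(0,1]$.

**Proof.** The map $M\mapsto1_{(-\infty,\mu]}(M)$ on Hermitian matrices is semialgebraic. So each $\varpi_i$ is bounded and globally subanalytic on $O_i$. We have
$$p=\sum_i\phi_i^2\,(W^*U_i)\,\varpi_i\,(U_i^*W).\tag{22}$$
Thus the entries of $p$ are finite sums of products $\phi u$, where $\phi\in C_c^\infty(O_i)$ and $u$ is the real or imaginary part of an entry of $\varpi_i$.

(a) On lines parallel to a coordinate axis, $u$ is bounded and has a uniformly bounded number of intervals of monotonicity. Its variation on these lines is therefore uniformly bounded. Hence $u\in BV$ and $p\in BV$.

By (B4) and the area formula, for $\sigma$-almost every $k\in F_\mu$ there is a coordinate direction $e$ such that $\varpi^\pm(k)$ are the one-sided limits of $\varpi(k+se)$ at $s=0$.

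By Rellich's theorem [Ka, Ch. II, §6], the matrix $M(k+se)$ has eigenvalues and an orthonormal eigenbasis that are analytic in $s$. On each side of $0$, for small $s$, each eigenvalue stays below $\mu$, stays above $\mu$, or is identically $\mu$. Both one-sided limits are consequently diagonal in the eigenbasis at $s=0$. So $\Pi^+$ and $\Pi^-$ commute. Since $WW^*\Pi^\pm=\Pi^\pm$, we get
$$p^+p^-=W^*\Pi^+\Pi^-W=p^-p^+.$$

(b) Fix an integer $K>1/q$. We first find a closed set $\Sigma\subset\mathbb T^d$ such that, with $\delta(k)=\operatorname{dist}(k,\Sigma)$,
$$|\{\delta<h\}|\le Ch\quad(h>0),\qquad |\partial^\alpha p(k)|\le C\delta(k)^{-|\alpha|}\quad(k\notin\Sigma,\ |\alpha|\le K).\tag{23}$$
By (22) and Leibniz's rule, it suffices to do this for each $u$ on its cube $O$. We use the monotonicity argument familiar from the Yomdin–Gromov lemma.

Choose finitely many unit vectors $e$ such that, for each $j\le K$, the operators $(e\cdot\nabla)^j$ span all partial derivatives of order $j$. Cell decomposition gives a closed globally subanalytic set $\Sigma$, with $\partial O\subset\Sigma\subset\overline O$ and $\dim\Sigma\le d-1$, such that $u$ is $C^{K+1}$ off $\Sigma$. We may also arrange that each $(e\cdot\nabla)^ju$, $j\le K+1$, has constant sign, possibly zero, on each component of $O\setminus\Sigma$.

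Put $g(s)=u(k+se)$ for $|s|<\delta(k)$. For $1\le j\le K$, the function $g^{(j)}$ is monotone. On one half of the interval it therefore has constant sign and modulus at least $|g^{(j)}(0)|$. A $j$th finite difference on that half, with step $\delta(k)/(2j)$, gives
$$|g^{(j)}(0)|\,(\delta(k)/2j)^j\le2^j\|u\|_\infty.$$
This proves the derivative bounds in (23).

The level sets $\{\delta=h\}$, $0<h\le1$, form a bounded globally subanalytic family of sets of dimension at most $d-1$. Uniform finiteness and the Cauchy–Crofton formula bound their areas uniformly. The coarea formula gives the volume bound in (23).

By (23), the Taylor polynomial of $p$ at $k$ of degree $K-1$ approximates $p(k+\zeta)$ with error at most $C(|\zeta|/\delta(k))^K$. For $|\zeta|\le\delta(k)/2$, this is Taylor's theorem. For larger $\zeta$, it follows by bounding each term separately. The moments of $\rho$ of positive order vanish, so
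$$|p(k)-p_t(k)|\le C\min\{1,(t\delta(k))^{-K}\}.$$
At most $C2^it^{d-1}$ of the cubes $\Omega$ lie within distance $2^i/t$ of $\Sigma$. Hence
$$\beta_q(t)\le C\sum_{i\ge0}2^{i(1-Kq)}<\infty.$$

(c) For a cube $O'\Subset O$, a coordinate direction $e$ and small $h>0$, put
$$\varphi(h)=\int_{O'}|u(k+he)-u(k)|^2\,dk.$$
By (B4), on almost every line in direction $e$, the function $u$ agrees almost everywhere with a continuous function. The contribution of that line to $\varphi(h)/h$ is at most the variation of this function times its modulus of continuity at $h$. Dominated convergence gives $\varphi(h)=o(h)$.

Now $\varphi(h)$ is the volume of a fibre of a bounded globally subanalytic family. Since $j\ge0$ in (21), the relation $\varphi(h)=o(h)$ forces $\lambda>1$, unless $\varphi$ vanishes for small $h$. By (22), there is therefore an $\epsilon\in(0,1)$ with
$$\|p(\cdot+\zeta)-p\|_{L^2}^2\le C|\zeta|^{1+\epsilon}\qquad(\zeta\in\mathbb R^d).$$
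Minkowski's inequality gives $\beta_2(t)=(2\pi)^{-d}\,t\,\|p-p_t\|_{L^2}^2\le Ct^{-\epsilon}$.

Choose $\vartheta\in(0,1)$ with $q=(1-\vartheta)q/2+2\vartheta$. By Hölder's inequality and (b),
$$\beta_q(t)\le\beta_{q/2}(t)^{1-\vartheta}\beta_2(t)^\vartheta\le Ct^{-\epsilon\vartheta}.$$
This is summable over $t=2^j$. ∎

### 6.3. Conclusion

Propositions 5(a) and 8 give, for $0<q\le1$ and every finite $E\subset\mathbb Z^d$,
$$\|[1_E,P]\|_q^q\le\begin{cases}C|\partial E|\log(2+|E|)&\text{for every }\mu,\\ C|\partial E|&\text{if }\sigma(F_\mu)=0.\end{cases}\tag{24}$$
Since $\|[1_E,P]\|\le1$, these bounds also hold for $q>1$.

If $\Lambda$ is Lipschitz, choose $0<q<\min(2\gamma,1)$. Under the finite-perimeter hypothesis, choose $q=2-2/d$. In both cases $q/2<\gamma$ and (3) holds.

The first bound in (24), together with (16), gives (18). Propositions 7 and 8(a) then prove (1). If $\sigma(F_\mu)=0$, the second bound in (24) gives
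$$|T_L(f)|\le C\operatorname{Tr}(X-X^2)^{q/2}\le CL^{d-1}.$$

For every unit vector $n$, the integral $\int_{\partial^*\Lambda}|\nu\cdot n|\,d\sigma$ is positive. Otherwise $1_\Lambda$ would be invariant under translation in direction $n$, which is impossible for a bounded set of positive measure. Thus $\mathcal J>0$ exactly when $\sigma(F_\mu)>0$.

Finally, suppose that $\mu$ is interior to the range of the $j$th band function. Then $\operatorname{tr}p(k)=\operatorname{rank}\Pi(k)$ is at least $j$ on one nonempty open set and less than $j$ on another. A nonconstant integer-valued $BV$ function has a jump set of positive $\sigma$-measure. Hence $\sigma(F_\mu)>0$. Theorem 1 is proved. ∎

**Remark.** Let $H=M(D)$ be a tight-binding Hamiltonian on $\ell^2(\mathbb Z^d;\mathbb C^N)$, with $M$ real-analytic and Hermitian. Proposition 8 applies directly to $p=1_{(-\infty,\mu]}(M)$, and Lemma 6 is not needed. So Theorem 1 holds for the regions $E_L$, for every bounded $\Lambda$ of finite perimeter and every $\gamma>0$. Moreover, (24) bounds every Rényi entropy of an arbitrary finite region.

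## 7. Proof of Theorem 2

**Parts 1 and 2.** Replacing $(\Lambda,\Gamma)$ by $(c\Lambda,c^{-1}\Gamma)$ changes neither $T_L(f)$ nor $\mathcal J$. So assume that $\Gamma\subset[-1,1]^d$.

Choose $w$ such that $\hat w\in C_c^\infty((-\pi,\pi)^d)$ is real and equals $1$ on $\Gamma$. Then $\widehat{Wc}=\hat w\hat c$, and (14) holds with $N=1$ and $p=1_\Gamma$.

Proposition 5(b), (3) and (16) give (18) with $q=2-2/d$. This proves part 2. Proposition 7 then proves part 1.

**Part 3.** Let $\Gamma=[-\pi,\pi]^d$. Define $r_j>0$ by $r_j^{d-1}=j^{-2}2^{-j-2}$, and put
$$\Lambda=\bigcup_{j\ge1}\Lambda_j,\qquad \Lambda_j=2^{-j}\bigcup_{z\in\{0,\dots,2^j-1\}^d}\big(z+[0,r_j]^d\big).$$
Then $\Lambda\subset[0,1]^d$ and $|\Lambda|\le\sum_jr_j^d\le1/4$. Also
$$\operatorname{Per}\Lambda\le\sum_j2d\,2^jr_j^{d-1}<\infty.$$

Take $L=2^j$. The functions $u=\sum_zc_z1_{z+[0,r_j]^d}$, with $z\in\{0,\dots,L-1\}^d$, form an $L^d$-dimensional subspace of $L^2(L\Lambda)$. On $\Gamma$, the Fourier transform of $1_{[0,r_j]^d}$ has modulus at least $(2r_j/\pi)^d$. Parseval's identity gives
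$$\langle u,Xu\rangle\ge(2/\pi)^{2d}\,r_j^d\,\|u\|^2.$$
So $X$ has at least $L^d$ eigenvalues that are at least $(2/\pi)^{2d}r_j^d$. Since $\operatorname{Tr}X=L^d|\Lambda|\le L^d/4$, at most $L^d/2$ eigenvalues exceed $1/2$.

For $0<\alpha<1-1/d$, we have $h_\alpha(s)\ge cs^\alpha$ on $[0,1/2]$. Therefore
$$T_L(h_\alpha)\ge cL^dr_j^{d\alpha}\ge c\,L^{d-\alpha d/(d-1)}(\log L)^{-2}.$$
The exponent of $L$ is greater than $d-1$. This proves part 3. ∎

## References

[AFP] L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford, 2000.

[Az] A. Azimifard, *Plunge bounds for Fourier concentration operators: geometry, smoothing, and wave packets*, arXiv:2610.09406.

[Ba] E. Basor, *Trace formulas for Toeplitz matrices with piecewise continuous symbols*, J. Math. Anal. Appl. 120 (1986).

[BM] L. Bollmann, P. Müller, *The Widom–Sobolev formula for discontinuous matrix-valued symbols*, arXiv:2311.06036.

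[BS] M. Birman, M. Solomjak, *Spectral Theory of Self-Adjoint Operators in Hilbert Space*, Reidel, 1987.

[CLR] G. Comte, J.-M. Lion, J.-P. Rolin, *Nature log-analytique du volume des sous-analytiques*, Illinois J. Math. 44 (2000).

[DM] L. van den Dries, C. Miller, *Geometric categories and o-minimal structures*, Duke Math. J. 84 (1996).

[FLSS] S. Fournais, M. Dam Larsen, R. Seiringer, J. P. Solovej, *The Widom conjecture with optimal regularity assumptions*, as cited in [KL].

[GK] D. Gioev, I. Klich, *Entanglement entropy of fermions in any dimension and the Widom conjecture*, Phys. Rev. Lett. 96 (2006), 100503.

[Ka] T. Kato, *Perturbation Theory for Linear Operators*, 2nd ed., Springer, 1976.

[KL] A. Kulikov, M. Dam Larsen, *Sharp estimates for eigenvalues of localization operators with applications to area laws*, arXiv:2603.23832.

[KST] M. Kobayashi, M. Sugimoto, N. Tomita, *Trace ideals for pseudo-differential operators and their commutators with symbols in α-modulation spaces*, arXiv preprint, 2007.

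[Ku] P. Kuchment, *Tight frames of exponentially decaying Wannier functions*, J. Phys. A 42 (2009).

[LSS] H. Leschke, A. V. Sobolev, W. Spitzer, *Scaling of Rényi entanglement entropies of the free Fermi-gas ground state: a rigorous proof*, arXiv:1312.6828.

[LW] H. Landau, H. Widom, *Eigenvalue distribution of time and frequency limiting*, J. Math. Anal. Appl. 77 (1980).

[MS] P. Müller, R. Schulte, *Stability of a Szegő-type asymptotics*, arXiv:2104.12765.

[MZ] P. Ma, D. Zheng, *Widom asymptotics for spatial compressions of Schrödinger spectral projections*, arXiv:2610.29076.

[PfS] P. Pfeiffer, W. Spitzer, *Logarithmically enhanced area-laws for fermions in vanishing magnetic fields in dimension two*, arXiv:2307.01699.

[PS] B. Pfirsch, A. V. Sobolev, *Formulas of Szegő type for the periodic Schrödinger operator*, Comm. Math. Phys. 358 (2018).

[RS] M. Reed, B. Simon, *Methods of Modern Mathematical Physics IV*, Academic Press, 1978.

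[So] A. V. Sobolev, *Pseudo-differential operators with discontinuous symbols: Widom's conjecture*, Mem. Amer. Math. Soc. 222 (2013); see also arXiv:1312.1835 and arXiv:1504.07261.
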